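# Finite time blow-up for the two-dimensional compressible Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen, Miao and Zhang [4] proved global well-posedness of the barotropic Navier–Stokes equations for data close to equilibrium in critical spaces. We show that in two dimensions, with constant viscosities and positive density, large solutions can break down. For every $1<\gamma<1+1/\sqrt2$ and every $N$, there is a smooth pressure law with $P'\approx\rho^{\gamma-1}$ for which a compactly supported $C^N$ force drives a fluid at rest to an implosion. For $P'=\rho^{\gamma-1}$ with $\gamma<1$, blow-up occurs from smooth data without any force. The proof of the first result follows a closed loop of self-similar Euler flows along which the Reynolds number increases.

## 1. Introduction

This paper is concerned with the system

$$\begin{cases}\partial_t\rho+\operatorname{div}(\rho u)=0,\\ \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)-\mu\Delta u-(\lambda+\mu)\nabla\operatorname{div}u+\nabla P(\rho)=\rho f\end{cases}\tag{1.1}$$

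in $\mathbb R^2$. The viscosities are constants with $\mu>0$ and $\nu:=\lambda+2\mu>0$, the pressure is smooth with $P'>0$, and $f$ is a given force. The state at infinity is $(\bar\rho,0)$ with $\bar\rho>0$.

Near equilibrium the picture is well understood. Matsumura and Nishida [15] obtained global smooth solutions, and Danchin [7] reached the critical regularity. Chen, Miao and Zhang [4] and Charve and Danchin [3] extended the theory to highly oscillating velocities. These results hold for every pressure law with $P'(\bar\rho)>0$.

For large data, weak solutions exist when $P'$ is comparable to $\rho^{\gamma-1}$ with $\gamma>1$; see Lions [14] and Feireisl [9]. Since planar incompressible flows are globally regular, it is natural to expect the same of (1.1). Desjardins [8] showed that only the growth of the density can prevent it. Regularity holds if the bulk viscosity grows with the density [19, 12], or under a scale-invariant smallness condition [20]. In the other direction, the breakdown found by Xin [21] is caused by vacuum, and in Vaigant's example [18] the force is itself singular.

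In three dimensions, Merle, Raphaël, Rodnianski and Szeftel [16] constructed implosions from self-similar Euler flows; see also [1, 2, 17]. Shao, Wang, Wei and Zhang [17] point out that this mechanism fails in the plane, and that blow-up there remains unknown.

Let us explain the obstruction and how we get around it. Consider a radial Euler flow collapsing at $t=0$, with density $|t|^{-b}$ and length scale $|t|^\kappa$. Its Reynolds number is $|t|^{-g}$, where
$$g=b+1-2\kappa .$$
Viscosity is negligible only if $g>0$. For a power law with exponent at least $1$, the condition at the sonic point forces $g<0$ (Remark 2.3).

However, the admissible flows form a connected two-parameter family, in which the exponent of the pressure law also varies. At one end, $(b,\kappa)\approx(2,1)$: the Reynolds number grows quickly while the speed is nearly constant. At the other end, $(b,\kappa)\approx(0,1/\sqrt2)$: the speed grows while the Reynolds number decays slowly. If the local exponent of $P$ varies slowly and periodically in $\log\rho$, a solution can shuttle between the two ends. On average both the speed and the Reynolds number then increase.

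These flows are only finitely differentiable at the sonic line. The two ends can be joined through flows of arbitrarily high regularity, and this allows us to correct for the viscosity to any finite order.

Our main result is the following.

**Theorem 1.1.** *Let $1<\gamma<1+1/\sqrt2$ and let $N\ge3$ be an integer. There is a smooth, positive, periodic function $h$ with the following property. Assume that*
$$P'(\rho)=\rho^{\gamma-1}h(\log\rho)\quad\text{for all large }\rho .$$
*Then for all $\mu,\lambda,\bar\rho$ as above, there are $T>0$ and a compactly supported radial force $f\in C^N([0,T]\times\mathbb R^2)$ such that the solution of (1.1) with data $(\bar\rho,0)$ blows up at time $T$.*

*More precisely, on $[0,T)$ the solution is of class $C^{N+2}$, has positive density, and equals $(\bar\rho,0)$ outside a fixed ball. For some $\bar b>1/\gamma$, as $t\to T$,*
$$\rho(t,0)\approx(T-t)^{-\bar b},\qquad \|u(t)\|_{L^\infty}\gtrsim (T-t)^{-\bar b(\gamma-1)/2}.$$

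For sublinear pressures no force is needed.

**Theorem 1.2.** *Assume that $P'(\rho)=a\rho^{\gamma-1}$ for large $\rho$, with $a>0$ and $\gamma<1$. Let $f=0$. There is a radial $u_0\in C_c^\infty(\mathbb R^2)$ such that the smooth solution with data $(\bar\rho,u_0)$ blows up at a finite time $T$. The velocity stays bounded, and $\rho(t,0)\approx(T-t)^{-2}$.*

**Remark 1.3.** The range in Theorem 1.1 contains $\gamma=7/5$ and $\gamma=5/3$. The pressure satisfies $P'\approx\rho^{\gamma-1}$ at infinity and may equal $\rho^\gamma$ on any prescribed bounded range of densities. Hence planar regularity is false under the structural assumptions of the weak solution theory, for forces of any fixed finite smoothness. Theorem 1.2 shows that the smallness assumption in [4] cannot be removed for $n=2$.

**Remark 1.4.** We do not settle the case $P=\rho^\gamma$, $\gamma\ge1$. The law in Theorem 1.1 is not convex and depends on $N$, and the force is not zero.

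**Remark 1.5.** The phase plane of Section 2 goes back to Guderley and is studied in [16, 1]. Orbits of limited regularity were used by Jenssen and Tsikkou [11]. Solving hyperbolic systems sideways is standard in control theory [13]. Leaving a small residual as a force is the strategy of Córdoba and Martínez-Zoroa [6]. The proof of Theorem 1.2 draws on the flat Burgers profiles of [5] and the dust-like collapse of [10].

Section 2 constructs the self-similar flows and the loop. Section 3 treats the linearized system near the sonic line, and Section 4 builds Euler solutions that follow the loop. The two theorems are proved in Sections 5 and 6. An appendix deals with the Cauchy problem posed on the axis.

## 2. Self-similar waves of the Euler equations

In Sections 2–5 the singular time is $t=0$, and we write $\tau=-t$, $s=-\log\tau$, $r=|x|$. All fields are radial. With $c^2=P'(\rho)$, the Euler equations with a source are

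$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_tu+u\cdot\nabla u+c^2\nabla\log\rho=F.\tag{2.1}$$

### 2.1. The phase plane

Let $c=\rho^\alpha$, $\Gamma=1+2\alpha$ and $\alpha b=1-\kappa$. For a constant $R>0$ put
$$\rho=\tau^{-b}e^{\Sigma},\quad u=-\frac r\tau V,\quad c=\frac r\tau C,\quad \xi=\log\frac r{R\tau^\kappa},\quad X=\kappa-V .$$
Then $C=R^{-1}e^{\alpha\Sigma-\xi}$, and (2.1) becomes

$$\begin{aligned}\partial_s\Sigma+X\partial_\xi\Sigma-\partial_\xi V&=2V-b,\\ \partial_sV+X\partial_\xi V-C^2\partial_\xi\Sigma&=-V(1-V)-\tau^2F/r.\end{aligned}\tag{2.2}$$

The characteristic speeds are $D_\pm=X\pm C$. In the variables $W_\pm=\int_0^\Sigma C\,d\Sigma\mp V$, with the integral taken at fixed $\xi$, the system is diagonal:

$$\partial_sW_\pm+D_\pm\partial_\xi W_\pm=N_\pm(\xi,W)\pm\tau^2F/r.\tag{2.3}$$

A *wave* is a solution independent of $s$, with $F=0$. Set
$$\Delta=X^2-C^2,\qquad \varphi(V)=X(2V-b)-V(1-V).$$
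Waves are orbits of

$$\dot V=XV(1-V)-C^2(2V-b),\qquad \dot C=C(\Delta-\alpha\varphi),\qquad\dot\xi=-\Delta .\tag{2.4}$$

Denoting $d/d\xi$ by a prime, we have along a wave

$$\big(\log (CX^\alpha)\big)'=-\frac{1-\Gamma V}{X}.\tag{2.5}$$

We use the sonic point $P_*=(V_*,C_*)$ as the parameter. Given $0<V_*<1$ and $C_*>0$, define
$$e=\frac{V_*(1-V_*)}{C_*},\qquad \kappa=V_*+C_*,\qquad b=2V_*-e,\qquad\alpha=\frac{1-\kappa}b .$$
Then $\varphi(V_*)=0$, and

$$\varphi'(V_*)=2\kappa-1-e,\qquad 1-\Gamma V_*=C_*-\alpha e=\frac{V_*\big(2C_*^2-(1-V_*)^2\big)}{bC_*}.\tag{2.6}$$

Let $\mathcal P$ be the set of $P_*$ with $\Gamma>0$ and
$$C_*>\underline C(V_*):=\max\Big\{\frac{1-V_*}{\sqrt2},\ \frac{1-2V_*+\sqrt{1+4V_*(1-V_*)}}4\Big\}.$$
On $\mathcal P$ we have $b>(2-\sqrt2)V_*$, and both quantities in (2.6) are positive. Since $\varphi$ is a concave quadratic, $\varphi<0$ for $V<V_*$.

Put $p=V_*-V$ and $q=V+C-\kappa=-D_-$. From (2.4),

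$$\begin{aligned}&\dot p=C\varphi,\quad\dot q=-(1+\alpha)C\varphi&&\text{on }q=0,\\ &\dot p=e(C^2-C_*^2),\quad \dot q=-(e+C)(C^2-C_*^2)&&\text{on }p=0.\end{aligned}\tag{2.7}$$

So the Jacobian matrix at $P_*$ is
$$-2C_*\begin{pmatrix}\varphi'/2&-e\\-(1+\alpha)\varphi'/2&e+C_*\end{pmatrix}.$$
The matrix in parentheses has negative off-diagonal entries. Its eigenvalues are therefore real and distinct, and they satisfy

$$\lambda_1+\lambda_2=2C_*+V_*+\frac{e-1}2\ge\frac12,\qquad\lambda_1\lambda_2=\frac12(1-\Gamma V_*)(2\kappa-1-e)>0.\tag{2.8}$$

Order them as $0<\lambda_1<\lambda_2$. Then $P_*$ is a stable node. Its slow direction lies in $\{pq>0\}$ and its fast direction in $\{pq<0\}$.

For a wave $W$, let $\mathcal M(\xi)$ be the matrix with rows $\partial_WN_\pm-W_\pm'\,\partial_WD_\pm$. This is the zero-order part of the linearization of (2.3).

**Lemma 2.1.** *Let $M\ge1$, and let $P_*$ range over a compact subset of $\mathcal P$ on which $\lambda_2>(M+3)\lambda_1$. There is a family of waves with $\rho(t,0)=\tau^{-b}$ such that:*

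*(a) $(\log\rho,u)$ belongs to $C^{M+2}_{loc}(\{t\le0\}\setminus\{(0,0)\})$ and depends continuously on $P_*$ in that space;*

*(b) for a constant $R$ depending continuously on $P_*$, we have $D_+>0$, $D_-$ has the sign of $\xi$, and $D_\pm\to\kappa$ as $\xi\to\infty$;*

*(c) $D_-'(0)=\lambda_1$ and $\mathcal M_{--}(0)=\lambda_2$.*

**Proof.** *The interior.* Lemma 7.1 gives a smooth solution near the axis with $\rho(t,0)=\tau^{-b}$. By uniqueness it is self-similar. At the axis $C\to\infty$ and $V\to b/2\in(0,V_*)$, so the orbit starts in $\{0<V<V_*,\ q>0\}$. This region is forward invariant, by (2.7) and because $\dot V=bC^2$ on $V=0$.

In this region $C>C_*$, and (2.5) is bounded above by a negative constant. Hence $C$ and $\xi$ remain bounded above. It follows that the $\omega$-limit set lies on $q=0$, and by (2.7) it is $\{P_*\}$. The orbit arrives along the slow direction. We choose $R$ so that it arrives at $\xi=0$.

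*The exterior.* Take the orbit through $(V_*,C_*-\delta_1)$, with $\delta_1>0$ small and independent of $P_*$. By (2.7) its forward half stays in $\{p<0,\ q<0\}$, so it tends to $P_*$ along the slow direction. We use this orbit for $\xi>0$.

Its backward half, on which $\xi$ increases, stays in $\{V<V_*,\ 0<C<X\}$, again by (2.7). There (2.5) gives $C\lesssim X^{-\alpha}$, with $-\alpha<1/2$. Thus $V'>0$ when $V$ is very negative, and the orbit is bounded.

If $\xi$ stayed bounded, the backward limit set would be $\{P_*\}$, which is impossible for a sink. So $\xi\to\infty$. Then (2.5) gives $C\to0$, and $V'=-V(1-V)/X+o(1)$ gives $V\to0$.

Near the origin of the phase plane, $V$ and $C$ are $O(e^{-\xi/\kappa})$, and $\Sigma'=\varphi/\Delta$ tends exponentially fast to $-b/\kappa$. So $u$ and $\log\rho$ have finite limits at $t=0$ for $r>0$. They are smooth there, because the equation for the wave is regular in the variable $e^{-\xi/\kappa}$. This proves (b).

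*The sonic point.* Both halves are tangent to the slow direction, so the wave is $C^1$. The slopes converge uniformly in the parameters, since the slow direction is attracting. From $\dot q\sim-2C_*\lambda_1q$ and $\dot\xi\sim2C_*q$ we get $D_-'(0)=\lambda_1$.

At $\xi=0$ we have $C\Sigma'-V'=e$, and therefore
$$\lambda_1=-(V'+C')=C_*-\alpha e-(1+\alpha)V'.$$
The equation for $W_-$ is
$$C\partial_s\Sigma+\partial_sV+D_-(C\partial_\xi\Sigma+\partial_\xi V)=C(2V-b)-V(1-V).$$
Linearize it with $\delta W_+=0$, that is, with $\delta V=\delta W_-/2$ and $\delta C=\alpha\,\delta V$. This gives
$$\mathcal M_{--}(0)=\tfrac12\big[(1+\alpha)(2V'+e)+\alpha e+2C_*+2V_*-1\big].$$
Adding $\lambda_1$ yields the trace in (2.8), which proves (c).

For $2\le i\le M+3$, the function $y=W_-^{(i)}$ solves
$$D_-y'=(\mathcal M_{--}-iD_-')\,y+k_i\qquad(\xi\ne0).$$
Here $k_i$ involves lower derivatives of $W_-$, and derivatives of $W_+$ of order at most $i$. Since $D_+>0$, the latter are expressed through lower derivatives. By induction $k_i$ is continuous. As $D_-\sim\lambda_1\xi$ and $\lambda_2-i\lambda_1>0$, the function $y$ is bounded and tends to $-k_i(0)/(\lambda_2-i\lambda_1)$ from both sides.

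These bounds are uniform in $P_*$. The waves depend continuously on $P_*$ in $C^0_{loc}$, so interpolation gives (a). ∎

### 2.2. The loop

For a periodic path in $\mathcal P$, a bar denotes the average over one period.

**Lemma 2.2.** *Let $1<\gamma<1+1/\sqrt2$. There is $g_0>0$ such that, for every $M$, there is a smooth $1$-periodic path $\theta\mapsto P_*(\theta)\in\mathcal P$ with*
$$\lambda_2\ge2(M+3)\lambda_1,\qquad \tfrac12\le\kappa\le2,\qquad 1+\frac{2(1-\bar\kappa)}{\bar b}=\gamma,\qquad\bar g:=\bar b+1-2\bar\kappa\ge g_0 .$$

**Proof.** By (2.8), $\lambda_1/\lambda_2\le16\lambda_1\lambda_2$. The product $\lambda_1\lambda_2$ vanishes on the graph of $\underline C$. By (2.6) it is also $O(C_*)$ as $C_*\to0$. Moreover $\underline C(V)<1-V$, and $\underline C$ decreases to $0$ near $V=1$.

Start just above the graph, with $V_*$ close to $0$. Follow the graph until $C_*$ is very small. Then keep $C_*$ fixed and let $V_*$ approach $1$. On the first part $\Gamma>1$, and on the second part $\Gamma$ is close to $1$. So the arc lies in $\mathcal P$, and $\lambda_1/\lambda_2$ is as small as we wish along it. At its two ends, $(b,\kappa)$ is arbitrarily close to $(0,1/\sqrt2)$ and to $(2,1)$.

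Travel back and forth along the arc. Spend a fraction $\sigma$ of the period at the first end, a negligible fraction in transit, and the rest at the second end. Up to arbitrarily small errors,
$$1+\frac{2(1-\bar\kappa)}{\bar b}=1+\Big(1-\frac1{\sqrt2}\Big)\frac\sigma{1-\sigma},\qquad\bar g=1-\sqrt2\,\sigma .$$
As $\sigma$ runs over $(0,1/\sqrt2)$, the first expression runs over $(1,1+1/\sqrt2)$. The intermediate value theorem gives the exact value $\gamma$, with $\sigma$ bounded away from $1/\sqrt2$ independently of $M$. ∎

**Remark 2.3.** On $\mathcal P$ we have $g=1-2C_*-e$ and $2C_*^2+V_*(1-V_*)>1-V_*$. If $\Gamma\ge1$, then $C_*\le1-V_*$, and so $g<0$. This is the obstruction mentioned in the introduction.

## 3. The linearized system near the sonic line

On the strip $\{s\in\mathbb R,\ |\xi|\le\eta\}$ we consider

$$\partial_sa_\pm+D_\pm\partial_\xi a_\pm=(\mathcal Ma)_\pm+k_\pm .\tag{3.1}$$

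The component $a_-$ is prescribed on both sides of the strip, and $a_+$ is prescribed on $\xi=-\eta$. For $\varrho\ge0$ we write $|a|_{i,\varrho}=\sum_{j\le i}\|e^{\varrho s}\nabla^ja\|_{L^\infty}$.

**Lemma 3.1.** *Let $i\ge1$ and $0\le\varrho\le\varrho_0$. Assume that $D_\pm,\mathcal M\in W^{i,\infty}$ and*
$$D_+\ge c_0,\qquad\pm D_-(s,\pm\eta)\ge c_0\eta,\qquad\mathcal M_{--}-i|\nabla D_-|\ge c_0,\qquad|\mathcal M|+|\nabla D_\pm|\le C_0 .$$
*If $\eta\le\eta_0(c_0,C_0,i,\varrho_0)$, then (3.1) has a unique solution with $|a|_{i,\varrho}<\infty$. For $0\le j\le i$,*
$$|a|_{j,\varrho}\le C\big(|k|_{j,\varrho}+|\text{boundary data}|_{j,\varrho}\big).$$
*The constant $C$ may depend on $\eta$ and on the $W^{i,\infty}$ norms of the coefficients.*

**Proof.** We integrate $a_-$ towards decreasing $s$. In this direction its characteristics enter through both sides, and $\mathcal M_{--}$ is a damping. The weight $e^{-\varrho s}$ is smaller at later times. Hence
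$$|a_-|_{0,\varrho}\le c_0^{-1}\big(C_0|a_+|_{0,\varrho}+|k|_{0,\varrho}\big)+|\text{data}|_{0,\varrho}.$$
The characteristics of $a_+$ cross the strip from left to right in time at most $2\eta/c_0$. Hence
$$|a_+|_{0,\varrho}\le C\eta\big(|a|_{0,\varrho}+|k|_{0,\varrho}\big)+C|\text{data}|_{0,\varrho},$$
with $C$ independent of $\eta$. For small $\eta$ these two inequalities give the case $j=0$ and uniqueness.

Now differentiate $j$ times. The tensor $\nabla^ja_-$ solves a transport equation with damping at least $\mathcal M_{--}-j|\nabla D_-|\ge c_0$. Its source is $O(|\nabla^ja_+|)$, plus data and derivatives of order less than $j$. The source for $\nabla^ja_+$ is $O(|\nabla^ja|)$, plus terms of the same kind.

The sides are not characteristic. So the required boundary values of $\nabla^ja_\pm$ are determined by the data and by derivatives of order less than $j$. The argument for $j=0$ now applies, and induction gives the estimate.

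Finally, $|D_-|\le2C_0\eta$. For small $\eta$, the function $-s+2\xi/c_0$ therefore increases along both families of characteristics, oriented as above. If the data vanish for large $s$, then (3.1) is an ordinary mixed problem in this time variable and is solvable. The general case follows by truncating the data and passing to the limit. ∎

## 4. The Euler system with a slowly varying pressure law

Fix $M\ge20$, $\varrho_0\ge0$, and a path given by Lemma 2.2. For small $\varepsilon>0$ let
$$\mathsf B(s)=\int_0^sb(\varepsilon s')\,ds',\qquad\mathsf K(s)=\int_0^s\kappa(\varepsilon s')\,ds' .$$
Since $b>0$, we may define the sound speed by

$$c\big(e^{\mathsf B(s)}\big)=e^{s-\mathsf K(s)}.\tag{4.1}$$

The functions $\mathsf B-\bar bs$ and $\mathsf K-\bar\kappa s$ are periodic. Hence
$$c^2=\rho^{\gamma-1}h(\log\rho)$$
with $h$ smooth, positive and periodic. This is the function in Theorem 1.1.

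The rescaling at level $s$ is defined by
$$\big(\rho^{[s]},u^{[s]},F^{[s]}\big)(t,x)=\big(e^{-\mathsf B(s)}\rho,\ e^{\mathsf K(s)-s}u,\ e^{\mathsf K(s)-2s}F\big)\big(e^{-s}t,\,e^{-\mathsf K(s)}x\big).$$
It preserves (2.1), with $c(\rho)$ replaced by $c(e^{\mathsf B(s)}\rho)/c(e^{\mathsf B(s)})$. As $\varepsilon\to0$, this function differs from $\rho^{\alpha(\varepsilon s)}$ by a quantity tending to zero in $C^\infty_{loc}$, uniformly in $s$.

Let $\mathcal A=\{t\le0,\ \frac14\le|t|+|x|\le4\}$ and
$$\|F\|_{i,\varrho}=\sup_{s\in\mathbb R}e^{\varrho s}\|F^{[s]}\|_{C^i(\mathcal A)}.$$
The rescaled copies of $\mathcal A$ cover $\{t\le0\}\setminus\{(0,0)\}$. We use the same notation for differences of solutions, measured through $(\log\rho^{[s]},u^{[s]})$.

**Proposition 4.1.** *For $\varepsilon$ and $\delta$ small enough, there is a map $\mathcal S$ with the following properties. Let $20\le i\le M$, and let $F$ be radial with $\|F\|_{i,0}\le\delta$. Then $(\rho,u)=\mathcal S(F)$ solves (2.1) on $\{t\le0\}\setminus\{(0,0)\}$, with*
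$$\rho(t,0)=e^{\mathsf B(-\log\tau)}.$$
*Each $(\log\rho^{[s]},u^{[s]})$ is close in $C^{i-10}(\mathcal A)$ to the wave with parameter $P_*(\varepsilon s)$. For two such sources and $0\le\varrho\le\varrho_0$,*

$$\|\mathcal S(F)-\mathcal S(\tilde F)\|_{i-10,\varrho}\le C\|F-\tilde F\|_{i,\varrho}.\tag{4.2}$$

**Proof.** We first choose $\eta$ in Step 2, and then $\varepsilon$ and $\delta$. The symbol $o(1)$ denotes a quantity tending to zero with $\varepsilon+\delta$, uniformly in $s$.

Given a continuous periodic function of $\theta$, we substitute $\theta=\varepsilon s$ and convolve in $s$ with a fixed mollifier. We call the result its smoothed version. On intervals of bounded length it is $o(1)$-close, with all its $s$-derivatives, to a frozen value.

Let $R(s)$ be the smoothed version of $R$, and set
$$\xi=\log r+\mathsf K(s)-\log R(s),\qquad\Sigma=\log\rho-\mathsf B(s),\qquad V=-\frac{\tau u}r,\qquad C=\frac{\tau c(\rho)}r .$$
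Define $W_\pm$ as before, integrating at fixed $(s,\xi)$. We obtain a diagonal system of the form (2.3). Near any level $s$, its coefficients are $o(1)$-close in $C^\infty_{loc}$ to those of the frozen system.

*Step 1: the region $\xi\le-\eta$.* After rescaling at level $s$, the prescribed density on the axis is $o(1)$-close to $\tau^{-b(\varepsilon s)}$. Lemma 7.1 gives a solution on $\xi\le\xi_0$, for a fixed $\xi_0$, which is $o(1)$-close to the wave. The solutions obtained at different levels agree, by uniqueness.

On $\xi_0\le\xi\le-\eta$ both speeds $D_\pm$ are bounded away from zero, so we take $\xi$ as the evolution variable. This is a one-dimensional hyperbolic Cauchy problem, posed on a bounded interval and with bounded speeds. By continuous dependence, its solution exists and is $o(1)$-close to the wave in $C^{i-3}$.

The difference of two solutions satisfies the usual linear estimate in $C^{i-4}$. The values at level $s$ depend only on data at levels $s+O(1)$. So this estimate also holds with the weight $e^{\varrho s}$.

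*Step 2: the strip $|\xi|\le\eta$.* Let $\bar W(s,\xi)$ be the smoothed version of the family of waves. By Lemma 2.1 it solves the system up to an error $o(1)$ in $C^M$. The unknown $a=W-\bar W$ must satisfy

$$\partial_sa_\pm+D_\pm(\bar W+a)\,\partial_\xi a_\pm=(\mathcal Ma)_\pm+\mathcal Q_\pm(a)+k_\pm .\tag{4.3}$$

Here $\mathcal Q$ vanishes to second order at $a=0$, and $|k|_{i,0}=o(1)$. On $\xi=-\eta$ we prescribe both components from Step 1. On $\xi=\eta$ we set $a_-=0$.

By Lemma 2.1(c),
$$\mathcal M_{--}=\lambda_2+O(\eta)+o(1),\qquad\nabla\big(D_-(\bar W)\big)=(0,\lambda_1)+O(\eta)+o(1).$$
Also $D_-(\bar W)=o(1)$ at $\xi=0$, and $\lambda_2-M\lambda_1\ge\lambda_2/2\ge1/8$. We fix $\eta$ so small that Lemma 3.1 applies whenever $a$ is sufficiently small in $W^{1,\infty}$.

Define $a^{n+1}$ by (4.3), with $D_\pm$ and $\mathcal Q$ evaluated at $a^n$, starting from $a^0=0$. By Lemma 3.1, all iterates are $o(1)$ in $W^{i-4,\infty}$. The source in the equation for $a^{n+1}-a^n$ is $o(1)\,|a^n-a^{n-1}|$, so the sequence converges in $L^\infty$. This gives a solution, which is unique among those that are small in $W^{1,\infty}$.

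The difference of two solutions solves (3.1), with $\mathcal M$ changed by $o(1)$ in $W^{i-5,\infty}$. Lemma 3.1 gives its weighted estimate.

*Step 3: the region $\xi\ge\eta$.* Write the curve $\xi=\eta$ as $\tau=\tau_1(r)$. Use the coordinates $\vartheta=\tau/\tau_1(r)\in[0,1]$ and $y=\log r$. Measure the density and the velocity in the units of the level $s=-\log\tau_1(r)$.

In the characteristic equations, the coefficient of $\partial_\vartheta$ is then a positive multiple of $D_\pm$. By Lemma 2.1(b) it is bounded below along the waves, including at $\vartheta=0$. The waves are smooth solutions independent of $y$.

We thus have a regular hyperbolic Cauchy problem from $\vartheta=1$ to $\vartheta=0$. Its data are $o(1)$-close to those of a wave. Existence, closeness and the weighted difference estimate follow as in Step 1.

The curves $\xi=\pm\eta$ are not characteristic, and the Cauchy data agree across them. So the three pieces form one solution of class $C^{i-10}$. By the uniqueness in each step, it does not depend on $i$. ∎

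## 5. Proof of Theorem 1.1

Take $g_0$ from Lemma 2.2 and choose an integer $J$ with $Jg_0>2N+2$. Set
$$M=12J+N+20,\qquad\varrho_0=2(J+1).$$
Choose the path for this $M$, and note that $\bar g\le2$. Then fix $\varepsilon$ and $\delta$ as in Proposition 4.1.

### 5.1. Correction for the viscosity

A radial velocity is a gradient, so the viscous term in (1.1) equals $\nu\Delta u$. Under rescaling,

$$\Big(\frac{\nu\Delta u}\rho\Big)^{[s]}=\nu e^{-(\mathsf B(s)+s-2\mathsf K(s))}\,\frac{\Delta u^{[s]}}{\rho^{[s]}},\qquad\mathsf B(s)+s-2\mathsf K(s)=\bar gs+O(1).\tag{5.1}$$

Let $\chi(t,x)=\chi_0(e^{s_0}t,e^{\mathsf K(s_0)}x)$, where $\chi_0$ is a fixed radial bump function equal to $1$ near the origin. Define
$$F_0=0,\qquad(\rho_j,u_j)=\mathcal S(F_j),\qquad F_{j+1}=\chi\,\frac{\nu\Delta u_j}{\rho_j}\qquad(0\le j\le J).$$
If $s_0$ is large, (5.1) gives inductively
$$\|F_j\|_{M-12j,0}\le Ce^{-\bar gs_0}\le\delta,$$
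so these definitions make sense.

We have $\|F_1-F_0\|_{M-12,\bar g}<\infty$. By (4.2) and (5.1),
$$\|F_{j+1}-F_j\|_{M-12(j+1),\,(j+1)\bar g}\le C\|F_j-F_{j-1}\|_{M-12j,\,j\bar g}.$$

Put $(\rho,u)=(\rho_J,u_J)$. The density tends to infinity as $(t,x)\to(0,0)$. So in a neighbourhood of that point, $\chi=1$ and $P'=c^2$. There $(\rho,u)$ solves (1.1) with
$$f=F_J-F_{J+1}.$$
Since $\kappa\le2$, at points of level $s\ge0$ we have
$$|\partial^\beta_{t,x}f|\le Ce^{(2+2N)s}e^{-(J+1)\bar gs}\qquad(|\beta|\le N).$$
The right side tends to zero as $s\to\infty$. Hence $f$ extends to a $C^N$ function up to $(0,0)$.

### 5.2. Localization

Away from $(0,0)$, the pair $(\rho,u)$ is of class $C^{N+4}$. Let $0\le\zeta\le1$ be a radial bump function supported near $(0,0)$ and equal to $1$ on $[-t_1,0]\times B_{r_1}$. The function $\mathfrak m(t)=\int\zeta(\rho-\bar\rho)\,dx$ satisfies
$$\mathfrak m'=\int\big((\rho-\bar\rho)\partial_t\zeta+\rho u\cdot\nabla\zeta\big)dx,$$
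so it is $C^{N+4}$ up to $t=0$.

Choose a radial $\omega\in C_c^\infty(\mathbb R^2)$, supported away from the spatial support of $\zeta$, with $\int\omega=1$ and $|\mathfrak m\omega|<\bar\rho$. Define
$$\tilde\rho=\bar\rho+\zeta(\rho-\bar\rho)-\mathfrak m\,\omega,\qquad\tilde u=-\frac1{\tilde\rho\,r}\int_0^r\partial_t\tilde\rho\;r'\,dr' .$$
This pair has positive density and satisfies the continuity equation. It equals $(\rho,u)$ on $[-t_1,0)\times B_{r_1}$. It equals $(\bar\rho,0)$ for early times and for large $r$. It is $C^{N+3}$ up to $t=0$, away from the origin.

Define $f$ by the momentum equation. Then $f$ has compact support, and it is of class $C^N$ by Section 5.1. Classical solutions of (1.1) with positive density are unique, so after a shift in time this is the solution starting from $(\bar\rho,0)$.

Finally,
$$\rho(t,0)=e^{\mathsf B(s)}\approx\tau^{-\bar b},\qquad\bar b\gamma=1+\bar g>1 .$$
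Near $\xi=0$ we have $V\approx1$, so there $|u|\approx e^{s-\mathsf K(s)}\approx\tau^{-\bar b(\gamma-1)/2}$. This proves Theorem 1.1. ∎

## 6. Proof of Theorem 1.2

We normalize $\bar\rho=1$. On any half-line $\rho\ge\rho_1>0$ we have
$$P'\le C\rho^{\gamma-1},\qquad\rho^j|P^{(j+1)}|\le C_jP' .$$
Only these bounds are used, so we may assume $\frac12\le\gamma<1$. Multiplying the velocity by $\varepsilon$ and rescaling time replaces $(\nu,P)$ by $(\varepsilon\nu,\varepsilon^2P)$. We work on $-1\le t<0$, with $\tau=-t$.

### 6.1. The Lagrangian equation

Write the particle paths as $x\mapsto x\,\phi(t,|x|)$, with $\phi(-1)=1$. Then
$$\rho=(\phi\psi)^{-1},\qquad\psi=\phi+x\cdot\nabla\phi .$$
Regard $\phi$ as a radial function on $\mathbb R^4$. Put
$$\mathcal K=\frac\phi r\,\partial_r\log(\phi\psi)=\frac{\phi\Delta\phi+|\nabla\phi|^2}\psi .$$
The momentum equation is

$$\phi_{tt}=\varepsilon\nu\,\phi\,\partial_t(\mathcal K/\phi)+\varepsilon^2\rho P'(\rho)\,\mathcal K.\tag{6.1}$$

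Fix an even integer $k$ with $d:=1-\gamma-1/k>0$. Let $\beta\in C_c^\infty$ be radial and nonincreasing, with $0\le\beta\le1$ and $\beta=1-|x|^k$ near $0$. Set
$$w=1-(1+t)\beta\approx\tau+\min(|x|,1)^k,\qquad\ell=w^{1/k}\langle x\rangle .$$
The function $w$ solves $w_{tt}=0$, and $w\le w+x\cdot\nabla w\le Cw$.

We take the initial velocity
$$\phi_t(-1)=-\beta+\chi_0(x)\sum_{0\le j<k/2}z_j|x|^{2j},\qquad|z|\le\zeta,$$
where $\chi_0$ is a radial bump function equal to $1$ near $0$. With $\Xi=\phi-w$, we assume on some time interval that

$$|\nabla^j\Xi|\le\eta\,w\,\ell^{-j},\qquad|\nabla^j\Xi_t|\le\eta\,\ell^{-j}\qquad(j\le2).\tag{6.2}$$

Here $\eta$ is fixed so small that $\phi\approx\psi\approx w$. The constants below do not depend on $\varepsilon,\zeta\le1$.

### 6.2. A priori estimates

Let $\mathsf c^2=\rho P'(\rho)\phi/\psi$, and for a large integer $m$ define
$$\mathcal E=\int\ell^{2m-4}\,\mathsf e\,dx,\qquad\mathsf e=|\nabla^m\phi_t|^2+w^{-2}|\nabla^m\phi|^2+\big(\varepsilon w^{-1}+\varepsilon^2\mathsf c^2\big)|\nabla^{m+1}\phi|^2 .$$
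This is finite, since $\phi-1$ decays rapidly at infinity as long as the solution is smooth.

Cover $\mathbb R^4$ with bounded overlap by balls $B$ whose radii are a small multiple of $\ell$. On each ball, $w$ and $\ell$ are comparable to constants $w_B$ and $\ell_B$. Boundedly many balls have $\ell_B$ in any given dyadic range.

Rescale $B$ to unit size, and put $\Phi=\phi/w_B$ and $U=\phi_t$. Then (6.1) reads

$$w_B\,\partial_tU=\mu_B(a_1\Delta U+a_2\Delta\Phi+a_3)+\kappa_B(a_4\Delta\Phi+a_5).\tag{6.3}$$

The coefficients $a_1,a_4,a_5$ are smooth functions of the position and of $(\Phi,\nabla\Phi)$. The coefficients $a_2,a_3$ depend also on $(U,\nabla U)$. All of them satisfy uniform bounds, and $a_1,a_4\approx1$. Moreover, with $\mathfrak g=w^d\langle x\rangle^{-1}$,
$$\mu_B\approx\frac{\varepsilon w}{\ell^2},\qquad\kappa_B\approx\frac{\varepsilon^2\mathsf c^2w^2}{\ell^2},\qquad\mu_B+\kappa_B\le C\varepsilon\,\mathfrak g_B^2 .$$

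Apply $\nabla^m$ to (6.1), multiply by $\ell^{2m-4}\nabla^m\phi_t$, and integrate by parts in the three terms of order $m+2$.

The $a_1$ term gives a dissipation comparable to $\varepsilon\int\ell^{2m-4}|\nabla^{m+1}\phi_t|^2$. The $a_4$ term gives the time derivative of the $\mathsf c^2$ part of $\mathcal E$, and $|\partial_t\mathsf c^2|\le C\mathsf c^2/w$. The $a_2$ term, and the time derivatives of the two remaining parts of $\mathsf e$, are bounded by a small fraction of the dissipation plus
$$C_0\int w^{-1}\ell^{2m-4}\,\mathsf e\,dx .$$
The constant $C_0$ does not depend on $m$.

All other terms are commutators, or contain a spatial derivative of the weight or of a coefficient. By (6.2) and the Moser inequalities, their contribution on $B$ is at most
$$\frac{C_m}{w_B}\Big[\mu_B\|\nabla^{m+1}U\|_{L^2}+(\mu_B+\kappa_B)\big(1+\|\nabla^{m+1}\Phi\|_{L^2}\big)\Big]\|\nabla^mU\|_{L^2}.$$
After absorbing part of the dissipation, this is at most $C_mw_B^{-1}(\mathfrak g_B\mathcal E_B+\mathfrak g_B^2)$, where $\mathcal E_B$ is the part of $\mathcal E$ on $B$.

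We also have $\partial_t\ell=-\beta\ell/(kw)$, $\mathfrak g/w\le\tau^{d-1}$ and $\sum_B\mathfrak g_B^2/w_B\le C\tau^{2d-1}$. Therefore
$$\frac d{dt}\mathcal E\le\int\Big(C_0-\frac{2m-4}k\beta\Big)\frac{\ell^{2m-4}}w\,\mathsf e\,dx+C_m\tau^{d-1}(1+\mathcal E).$$
Fix $m\ge k+5$ with $2m-4\ge2kC_0$. Where $\beta\ge1/2$ the first integrand is nonpositive, and elsewhere $w\ge1/2$. Gronwall's inequality gives $\mathcal E\le C$.

By the Sobolev inequality on each ball and (6.3),

$$|\nabla^j\Xi_{tt}|\le C\varepsilon\,w^{2d-1}\ell^{-j}\langle x\rangle^{-2}\qquad(j\le k).\tag{6.4}$$

Both $w$ and $\ell$ decrease in time, and $w\ge\tau$. Integrating (6.4) once, and for $j=k$ also twice, we obtain

$$|\nabla^j\Xi_t|\le C(\zeta+\varepsilon)\ell^{-j}\quad(j\le k),\qquad|\nabla^k\Xi|\le C(\zeta+\varepsilon)\quad\text{near }x=0.\tag{6.5}$$

### 6.3. Choice of the data

For $j<k/2$, let $\Xi_j(t)$ be the coefficient of $|x|^{2j}$ in the Taylor expansion of $\Xi$ at $0$. Put
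$$\mathsf z_j=\tau^{-1+2j/k}\big(\Xi_j+\tau\dot\Xi_j\big).$$
Then $\mathsf z(-1)=z$, and (6.4) gives

$$\tau\,\dot{\mathsf z}_j=(1-2j/k)\,\mathsf z_j+O(\varepsilon).\tag{6.6}$$

As long as $|\mathsf z|\le\zeta$, (6.5) yields $|\Xi_j|\le C(\zeta+\varepsilon)\tau^{1-2j/k}$. By Taylor's formula and (6.5),
$$|\nabla^j\Xi|\le C(\zeta+\varepsilon)\,w\,\ell^{-j}\qquad(j\le2)$$
near $x=0$. Away from $x=0$ we have $w\approx1$, and the same bound follows by integrating (6.5) in time.

Choose $\zeta$ small and then $\varepsilon\ll\zeta$. Then (6.2) holds with $\eta/2$ in place of $\eta$. Hence the solution remains smooth and satisfies (6.2) as long as $t<0$ and $|\mathsf z|\le\zeta$.

By (6.6), $|\mathsf z|$ is strictly increasing whenever $|\mathsf z|=\zeta$. Suppose that for every $z$ in the closed ball the trajectory reached this sphere before $t=0$. The exit point would depend continuously on $z$, and would equal $z$ when $|z|=\zeta$. This would be a retraction of the ball onto its boundary, which is impossible.

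So for some $z$, (6.2) holds on all of $[-1,0)$. For this solution
$$\rho(t,0)=\phi(t,0)^{-2}\approx\tau^{-2}.$$
The velocity $x\phi_t$ is bounded, by (6.4). Undoing the rescaling proves Theorem 1.2. ∎

## 7. Appendix

**Lemma 7.1.** *Let $i\ge6$. Let $c(\rho)$ and $\rho_*(t)$, $t\in I$, be smooth and positive, and let $F$ be a radial vector field of class $C^i$. There are $r_0,C>0$, depending only on bounds for these data, such that (2.1) has a unique radial $C^{i-2}$ solution with $\rho(t,0)=\rho_*(t)$ in the region*
$$\{r\le r_0,\ \operatorname{dist}(t,\partial I)\ge Cr\}.$$
*The solution is Lipschitz in $C^{i-2}$ with respect to $(c,\rho_*,F)\in C^{i+2}\times C^i\times C^i$. It is smooth if $F$ is smooth.*

**Proof.** Put
$$H=\frac{u^2}2+\int^\rho\frac{c^2}\rho\,d\rho,\qquad Q=\rho u,\qquad Z=(H,Q).$$
For small $u$, the matrix $\mathcal N=\partial(\rho,u)/\partial(H,Q)$ is symmetric and positive definite, with off-diagonal entries $O(Q)$. The equations become
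$$\partial_rZ+\begin{pmatrix}0&1\\1&0\end{pmatrix}\mathcal N(Z)\,\partial_tZ+\frac1r\begin{pmatrix}0\\Q\end{pmatrix}=\begin{pmatrix}F\\0\end{pmatrix}.$$
This system is hyperbolic in the direction $r$, with symmetrizer $\mathcal N$.

Extend the data to all $t$. Solve from $r=r'>0$, with $Q=0$ and with $H=H_*(t)$ corresponding to $\rho_*$. The second equation gives $|Q|/r\le\sup|\partial_t\rho|$.

In the energy identity for $Z_j=\partial_t^jZ$, the singular term satisfies
$$\frac1r\big\langle\mathcal NZ_j,(0,Q_j)\big\rangle\ge-C\,\frac{|Q|}r\,|Z_j|^2 .$$
Also $|\partial_r\mathcal N|\le C(|\partial_tZ|+|Q|/r+|F|)$. The usual $H^i$ estimate in $t$ therefore closes on an interval $r\le r_0$ that does not depend on $r'$. Letting $r'\to0$ gives a solution.

The singular term is linear in $Z$, so the same inequality applies to differences. The $H^{i-1}$ estimate on trapezoids then gives uniqueness, the domain of dependence, and Lipschitz dependence of $\partial_t^jZ$ for $j\le i-2$.

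Extend $H$ evenly and $Q$ oddly to $r<0$. Then
$$H=H_*+\int_0^r(F-\partial_tu)\,dr',\qquad Q=-r\int_0^1\partial_t\rho(t,\sigma r)\,\sigma\,d\sigma .$$
These formulas trade each $r$-derivative for a $t$-derivative, uniformly across $r=0$. They give the $C^{i-2}$ bounds for the radial fields $\rho$ and $u$, and for their differences. Higher regularity propagates in the same way. ∎
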